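\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}

\title[Maximal averages over Cantor sets]{Maximal averages over missing-digit Cantor sets:\\ the logarithmic loss}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Cantor maximal operators, Nikodym sets, missing digits}

\begin{document}

\begin{abstract}
We show that Bourgain's circular maximal theorem has an analogue for every missing-digit Cantor measure on the line, including the middle-third measure, with the loss of a power of $\log(1/\delta)$ at scale $\delta$. For almost every centre of dilation, a loss of this shape is necessary. We also find self-similar Cantor sets of dimension arbitrarily close to one for which a Lebesgue null set contains a scaled copy about every point.
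\end{abstract}
\maketitle

\section{Introduction}
A theorem of Bourgain \cite{Bo} and Marstrand \cite{Ma} states that a planar set containing a circle about each point of the unit square cannot have measure zero. On the line, the natural substitute for a circle is a Cantor set, and one asks how small a set can be if it contains a scaled copy of a given Cantor set about each point of an interval. We study this question, and the maximal inequality behind it, for Cantor sets defined by missing digits.

Fix an integer $b\geq 3$ and a set $D\subset\{0,\dots,b-1\}$ with $2\leq\#D\leq b-1$, and let
\[
C=\Big\{\sum_{i\geq 1}d_ib^{-i}\Bigm| d_i\in D\mbox{ for all }i\Big\}.
\]
Fix also $\theta\in\R$, which determines the centre of dilation. We call $E\subset\R$ a \emph{Nikodym set} for $C+\theta$ if for each $x\in[0,1]$ there is some $t\in[1,2]$ with $x+t(C+\theta)\subset E$. For $0<\delta\leq 1/2$, let $V(\delta)$ be the infimum, over all such sets, of the measure of the $\delta$-neighbourhood of $E$. Put $A=54b^6$.

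\begin{theorem}\label{basic}
For every $\theta$, we have
\[
V(\delta)\gg(\log 1/\delta)^{-A}.
\]
If $\#(D+D)<b$, then for almost every $\theta$ we have $V(\delta)\ll(\log 1/\delta)^{-c}$, where $c=c(b,D)>0$, and $C+\theta$ has a compact Nikodym set of measure zero.
\end{theorem}

The condition $\#(D+D)<b$ holds for the middle-half Cantor set, where $b=4$ and $D=\{0,3\}$. It also holds when $b=2k$ and $D=\{0,\dots,k-1\}$, and the dimension of these sets tends to one with $k$. The theorem of Bourgain and Marstrand therefore fails for self-similar Cantor sets in general, but for missing-digit sets it can fail only logarithmically.

\L aba and Pramanik \cite{LP} constructed random Cantor measures whose maximal operators are bounded on $L^p$, so that the associated Nikodym sets are never null. Shmerkin and Suomala \cite{SS} later did so in every dimension above $1/2$. Keleti's survey \cite{Ke} records that some other Cantor sets do have null Nikodym sets, but we know of no earlier self-similar example. For the middle-third set, Hochman \cite{Ho} showed that the union of the copies has larger dimension than $C$. M\'ath\'e observed that such bounds also follow from projection theorems (see \cite{Ke}). With the theorem of Ren and Wang \cite{RW}, that route gives dimension at least $(1+\dim C)/2$, which is a fixed power of $\delta$ short of Theorem \ref{basic}.

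Our main result concerns the maximal operator. Let $\mu$ be the probability measure on $C$ under which the digits $d_i$ are independent and uniform on $D$, and define
\[
M_\delta f(x)=\sup_{1\leq t\leq 2}\frac{1}{2\delta}\int\!\!\int_{-\delta}^{\delta}\big|f\big(x+t(y+\theta)+w\big)\big|\,dw\,d\mu(y).
\]
Implicit constants may depend on $b$, $D$, $\theta$ and $p$. We write $e(z)=e^{2\pi iz}$, and $|S|$ for the Lebesgue measure of $S$. No attempt has been made to optimise the exponents.

\begin{theorem}\label{main}
For every $\theta\in\R$, every $p>18b^6+1$ and every $0<\delta\leq 1/2$, we have
\[
\|M_\delta f\|_p\ll(\log 1/\delta)^{A/p}\|f\|_p.
\]
\end{theorem}

For the converse, we call $\theta$ \emph{rich} if, for all large $k$, every point of $\R/\Z$ lies within $b^{-k}$ of $b^n\theta$ for some $0\leq n\leq b^{2k}$. Almost every number is rich, and so is Champernowne's constant in base $b$.

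\begin{theorem}\label{sharp}
There is a constant $c=c(b,D)>0$ such that the following hold for every rich $\theta$.
\begin{enumerate}
\item[(i)] For $1\leq p<\infty$, the norm of $M_\delta$ on $L^p(\R)$ is $\gg(\log 1/\delta)^{c/p}$.
\item[(ii)] If $\#(D+D)<b$, then $V(\delta)\ll(\log 1/\delta)^{-c}$, and $C+\theta$ has a compact Nikodym set of measure zero.
\end{enumerate}
\end{theorem}

\begin{corollary}
Theorem \ref{basic} holds. Moreover, suppose that $E$ contains a set $x+t(C+\theta)$, with $t=t(x)>0$, for each $x$ in a set $S$ of positive outer measure. Then $E$ has positive Hausdorff measure for the gauge $\rho(\log 1/\rho)^{B}$, where $B$ depends only on $b$.
\end{corollary}
\begin{proof}
If $f$ is the indicator function of the $\delta$-neighbourhood of a Nikodym set, then $M_\delta f=1$ on $[0,1]$. Theorem \ref{basic} thus follows from Theorems \ref{main} and \ref{sharp}.

For the second claim, we shrink $S$ and rescale so that $t(x)\in[1,2]$, and we take $p=18b^6+2$. Cover $E$ by intervals of length at most $1/4$. Suppose that $n_k$ of them have length in $(2^{-k-1},2^{-k}]$, and let $f_k$ be the indicator function of the $2^{-k}$-neighbourhood of their union. Since $\sum_{k\geq 2}k^{-2}<1$, each $x\in S$ satisfies $M_{2^{-k}}f_k(x)\geq k^{-2}$ for some $k$. By Theorem \ref{main} and Chebyshev's inequality, the outer measure of $S$ is $\ll\sum_k n_k2^{-k}k^{A+2p}$, so we may take $B=A+2p$.
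\end{proof}

The closest earlier result to Theorem \ref{main} is due to \L aba \cite{La}. Given $\epsilon>0$, she used $\Lambda(p)$ digit sets and decoupling to construct a self-similar measure, depending on $\epsilon$, whose maximal operator loses at most $\delta^{-\epsilon}$. Theorem \ref{main} applies to every digit set, and by Theorem \ref{sharp} the shape of its bound cannot be improved uniformly in the centre. We do not decide whether the logarithm can be removed when $\theta$ is rational, nor whether the middle-third set, for which $\#(D+D)=b$, has a null Nikodym set.

To prove Theorem \ref{main}, we regard a pair $(x,t)$ as the line $y\mapsto x+ty$, and bound the overlap of such lines above $C$. This is an analogue of C\'ordoba's Kakeya estimate \cite{Co}. As in Tao, Vargas and Vega \cite{TVV}, we reduce to two transverse families of lines. As in Bennett, Carbery and Tao \cite{BCT} and Guth \cite{Gu}, we treat each family as parallel when passing from one scale to the next. Each step reveals one digit of $y$, and calls for a one-digit form of the $L^p$-improving property of $\mu$, a property found by Oberlin \cite{Ob} and Christ \cite{Ch}. When a one-digit estimate is iterated, carries commonly cost a constant factor per digit, as in the proof of \cite[Lemma 2.2]{Bi}. Here that would amount to a power of $\delta$. We avoid this by counting the two families with different windows, one of which absorbs the carries, so that the main term is reproduced with constant exactly one.

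One consequence is that $\mu$ differentiates all functions with a logarithmic amount of smoothness.

\begin{corollary}
Let $p>18b^6+1$ and $\beta>(A+1)/p$. Suppose that $f\in L^p(\R)$ satisfies $\|f(\cdot+w)-f\|_p\ll(\log 1/|w|)^{-\beta}$ for $0<|w|\leq 1/2$. Then $f$ has a Borel representative $f^*$ such that, for almost every $x$,
\[
\lim_{t\to 0^+}\int\big|f^*\big(x+t(y+\theta)\big)-f^*(x)\big|\,d\mu(y)=0.
\]
\end{corollary}
\begin{proof}
Define $M^*_\delta$ in the same way as $M_\delta$, but with the supremum over $0<t\leq 1$. The range $t\leq 4\delta$ is dominated by a single average over an interval of length $O(\delta)$. The rest is covered by $O(\log 1/\delta)$ dyadic ranges, to each of which Theorem \ref{main} applies after rescaling. Hence $M_\delta^*$ has norm $\ll(\log 1/\delta)^{(A+1)/p}$ on $L^p$.

Let $\delta_i=2^{-2^i}$, let $\chi_i$ be the uniform probability density on $[-\delta_i,\delta_i]$, and put $f_i=f*\chi_i$. Then $\|f-f_i\|_p\ll 2^{-i\beta}$. Let $f^*=\lim f_i$ where the limit exists, and $f^*=0$ elsewhere. We have $|f^*-f_j|\leq\sum_{i\geq j}|f_{i+1}-f_i|$ everywhere, and
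\[
f_{i+1}-f_i=\chi_{i+1}*(f-f_i)+\chi_i*(f_{i+1}-f).
\]
As $f_j$ is continuous, the upper limit of the integral in question is at most
\[
|f^*-f_j|(x)+\sum_{i\geq j}\big(M^*_{\delta_{i+1}}(f-f_i)(x)+M^*_{\delta_i}(f_{i+1}-f)(x)\big).
\]
This has $L^p$ norm $\ll\sum_{i\geq j}2^{i((A+1)/p-\beta)}$, which tends to zero as $j\to\infty$.
\end{proof}

Section \ref{Prelim} contains the digit-by-digit iteration and the bilinear estimate which it yields. We deduce Theorem \ref{main} in Section \ref{PfMain}, and give the constructions for Theorem \ref{sharp} in Section \ref{PfSharp}.

\section{Preliminaries}\label{Prelim}
We begin by normalising the digits. Write $D=d_0+gD'$, where $d_0=\min D$ and the elements of $D'$ have greatest common divisor one. Then $C+\theta=g(C'+\theta')$, where $C'$ is the Cantor set with digits $D'$ and $\theta'\in\R$. After a dilation of the line, it suffices to prove Theorem \ref{main} for $D'$. In this section and the next, we therefore assume that $0\in D$ and $\gcd D=1$. We fix
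\[
\eta=\frac{1}{18b^6},\qquad q=1+\eta,\qquad r=\frac q2.
\]
Thus $1/2<r<1$, and we frequently use the inequality $(\sum a_i)^r\leq\sum a_i^r$ for $a_i\geq 0$.

The first lemma deals with a single digit. It is a hypercontractive inequality of the kind studied by Ahlswede and G\'acs \cite{AG}, and we include a direct proof.

\begin{lemma}\label{digit}
Let $j$ and $d$ be independent and uniform on $\{0,\dots,b-1\}$ and $D$ respectively. For all $F,G\colon\Z\to[0,\infty)$, we have
\[
\E\big[F(j)^rG(j-d)^r\big]\leq\big(\E F(j)\big)^r\big(\E G(j-d)\big)^r.
\]
\end{lemma}
\begin{proof}
Form the bipartite graph whose left vertices are the values of $j$, whose right vertices are the values of $j-d$, and whose edges are the possible pairs $(j,j-d)$. It has fewer than $3b$ vertices, and each edge has probability at least $b^{-2}$.

We claim that this graph is connected. Label each left vertex by its component, to obtain a word of length $b$. If $d<d'$ are consecutive elements of $D$, then left vertices at distance $d'-d$ have a common neighbour, so the word has period $d'-d$. These gaps have sum less than $b$ and greatest common divisor one. By the theorem of Fine and Wilf \cite{FW}, a word of length at least $g+g'$ with periods $g$ and $g'$ has period $\gcd(g,g')$. Repeated application shows that our word is constant, which proves the claim.

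The lemma is trivial if either mean vanishes, so by homogeneity we may suppose that both means equal one. Put $u=F(j)^{1/2}$, $v=G(j-d)^{1/2}$ and $\Delta=(\E(u-v)^2)^{1/2}$. The values at the two ends of an edge differ by at most $b\Delta$, so any two values of $u$ or $v$ differ by at most $3b^2\Delta$. Since $\min u\leq 1\leq\max u$, all of them lie within $3b^2\Delta$ of $1$. As $u\leq\sqrt b$, the product $w=uv$ satisfies
\[
|w-1|\leq u|v-1|+|u-1|\leq 3b^3\Delta,\qquad \E w=1-\Delta^2/2.
\]
Concavity gives $w^\eta\leq 1+\eta(w-1)$, and hence
\[
\E w^{1+\eta}\leq 1+(1+\eta)\E(w-1)+\eta\E(w-1)^2\leq 1-\Delta^2/2+9b^6\eta\Delta^2=1.\qedhere
\]
\end{proof}

We next set up the quantities to be iterated. For a finite Borel measure $\gamma$ on $\R^2$, with total mass $\|\gamma\|$, let
\[
N_\gamma(y,z;\rho)=\rho^{-1}\gamma\{(x,t)\mid |x+ty-z|\leq\rho\}.
\]
This is the density of lines passing within $\rho$ of the point $(y,z)$, and its integral over $z\in\R$ is $2\|\gamma\|$. Our two windows are
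\[
\phi=\mathbf{1}_{[0,1)},\qquad \psi(s)=\int\phi(s+y)\,d\mu(y).
\]
Each takes values in $[0,1]$, is supported in $[-1,1]$, has integral one, and has integer translates which sum to one. Translating either of them by $a$ changes it by at most $2|a|$ in $L^1(\R)$. Moreover, we have
\begin{equation}\label{refine}
\phi(s/b)=\sum_{j=0}^{b-1}\phi(s-j),\qquad \psi(s/b)=\frac{1}{\#D}\sum_{d\in D}\sum_{j=0}^{b-1}\psi(s-j+d).
\end{equation}
The second identity follows from the first on writing $by=d+y'$, where $d$ is the leading digit of $y$, and $y'$ is independent of $d$ with law $\mu$.

Let $0<\nu\leq 1$. We say that a pair of probability measures $(\gamma_1,\gamma_2)$ on $\R^2$ is \emph{$\nu$-narrow} if $\gamma_1$ is supported where $|t|\leq\nu$ and $\gamma_2$ is supported where $|t-1|\leq\nu$. For $n\geq 0$ and $y=\sum d_ib^{-i}\in C$, write $y_n=\sum_{i\leq n}d_ib^{-i}$, and define
\begin{align*}
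U_n(y,z)&=b^n\int\phi\big(b^n(x+ty_n-z)\big)\,d\gamma_1(x,t),\\
W_n(y,z)&=b^n\int\psi\big(b^n(x+ty_n-z)\big)\,d\gamma_2(x,t).
\end{align*}
Let
\[
Q_n=\iint(U_nW_n)^r\,dz\,d\mu(y),
\]
and let $K_n=K_n(\nu)$ be the supremum of $Q_n$ over all $\nu$-narrow pairs. Both $U_n$ and $W_n$ are at most $b^n$ and have integral one in $z$, so Cauchy's inequality gives $K_n\leq b^{n\eta}$. In particular, $K_n$ is finite and $K_0\leq 1$. In the next two lemmas, the implicit constants are independent of $n$ and $\nu$.

\begin{lemma}\label{compare}
For every $\nu$-narrow pair, we have
\[
\iint\big(N_{\gamma_1}(y,z;8b^{-n})N_{\gamma_2}(y,z;8b^{-n})\big)^r\,dz\,d\mu(y)\ll K_n.
\]
\end{lemma}
\begin{proof}
We have $|t|\leq 2$ and $|y-y_n|\leq b^{-n}$. Thus if $|x+ty-z|\leq 8b^{-n}$, then $s=b^n(x+ty_n-z)$ satisfies $|s|\leq 10$, and so
\[
\sum_{|m|\leq 11}\phi(s+m)=\sum_{|m|\leq 11}\psi(s+m)=1.
\]
It follows that $N_{\gamma_1}(y,z;8b^{-n})$ is at most the sum of the functions $U_n$ formed from the translates of $\gamma_1$ by $(mb^{-n},0)$, for $|m|\leq 11$. The same holds for $\gamma_2$ and $W_n$. Translating either measure in $x$ preserves narrowness, so the integral is at most $23^2K_n$.
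\end{proof}

We now come to the inductive step.

\begin{lemma}\label{step}
We have $K_{n+1}\leq\big(1+O(\nu^{1/2})\big)K_n$.
\end{lemma}
\begin{proof}
Fix a $\nu$-narrow pair and the first $n$ digits of $y$, and let $d$ be the next digit. Write $h=b^{-n-1}$ and $s=(x+ty_n-z)/h$, so that
\[
U_{n+1}=h^{-1}\int\phi(s+td)\,d\gamma_1,\qquad W_{n+1}=h^{-1}\int\psi(s+td)\,d\gamma_2.
\]
The functions
\[
F(z)=h^{-1}\int\phi(s)\,d\gamma_1,\qquad G(z)=h^{-1}\int\psi(s)\,d\gamma_2
\]
do not depend on $d$. Replacing $td$ by $0$ in $U_{n+1}$ gives $F(z)$, while replacing it by $d$ in $W_{n+1}$ gives $G(z-dh)$. Put $R_1=|U_{n+1}-F(z)|$ and $R_2=|W_{n+1}-G(z-dh)|$. Then
\begin{equation}\label{split}
(U_{n+1}W_{n+1})^r\leq\big(F(z)G(z-dh)\big)^r+(R_1W_{n+1})^r+(FR_2)^r.
\end{equation}

We first treat the main term. Let $j$ be as in Lemma \ref{digit}. By (\ref{refine}), we have
\[
\E F(z+jh)=U_n(y,z),\qquad \E G\big(z+(j-d)h\big)=W_n(y,z).
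\]
We translate $z$ by $jh$ and apply Lemma \ref{digit} for each fixed $z$, to obtain
\begin{align*}
\E\int\big(F(z)G(z-dh)\big)^r\,dz&=\int\E\Big[F(z+jh)^rG\big(z+(j-d)h\big)^r\Big]\,dz\\
&\leq\int(U_nW_n)^r\,dz.
\end{align*}
After averaging over the first $n$ digits, this term contributes at most $Q_n$ to $Q_{n+1}$.

For the other two terms, fix $y$ and partition the $z$-axis into intervals $I$ of length $h$. A line which contributes to any of $U_{n+1}$, $W_{n+1}$, $F(z)$ or $G(z-dh)$ at the point $z$ has $|s|\leq 2b$. Let $m_i$ be the $\gamma_i$-measure of the set of lines for which $|s|\leq 2b$ at some $z\in I$. Each such line satisfies $|x+ty-z|\leq 5b^{-n}$ for all $z\in I$, and so
\[
m_i/h\ll N_{\gamma_i}(y,z;8b^{-n})\qquad(z\in I).
\]
On $I$ we have $F\leq m_1/h$ and $W_{n+1}\leq m_2/h$. The replacements above move the argument of each window by at most $b\nu$, whence $\int_IR_i\,dz\leq 2b\nu m_i$. Jensen's inequality now gives
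\begin{align*}
\int_I\big((R_1W_{n+1})^r+(FR_2)^r\big)\,dz&\leq 2h\big(2b\nu m_1m_2/h^2\big)^r\\
&\ll\nu^r\int_I\big(N_{\gamma_1}(y,z;8b^{-n})N_{\gamma_2}(y,z;8b^{-n})\big)^r\,dz.
\end{align*}
We sum over $I$, integrate in $y$ and use Lemma \ref{compare}. By (\ref{split}), this yields $Q_{n+1}\leq Q_n+O(\nu^rK_n)$, and the lemma follows because $r>1/2$.
\end{proof}

From now on, $J\geq 1$ is the integer with $2^{-J}\leq\delta<2^{1-J}$, so that $J\asymp\log 1/\delta$, and we abbreviate $N_\gamma(y,z;\delta)$ to $N_\gamma$. The iteration gives the following bilinear estimate.

\begin{lemma}\label{bilinear}
Let $\sigma\geq\delta/2$, and let $\tau_1,\tau_2\subset[1,2]$ be intervals of length $\sigma$ at distance at least $\sigma$ from each other. If $\gamma_i$ is a finite measure on $\R\times\tau_i$ for $i=1,2$, then
\[
\iint(N_{\gamma_1}N_{\gamma_2})^r\,dz\,d\mu(y)\ll J^2\sigma^{-\eta}\big(\|\gamma_1\|\,\|\gamma_2\|\big)^r.
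\]
\end{lemma}
\begin{proof}
We may suppose that $\tau_1$ lies to the left of $\tau_2$. Assume first that each $\gamma_i$ is a probability measure whose slopes lie within $\sigma J^{-2}$ of a point $t_i\in\tau_i$. Put $\lambda=t_2-t_1\in[\sigma,1]$, and substitute
\[
x'=x/\lambda,\qquad t'=(t-t_1)/\lambda,\qquad z'=(z-t_1y)/\lambda.
\]
Then $x+ty-z=\lambda(x'+t'y-z')$, and the images $\gamma_1',\gamma_2'$ form a $J^{-2}$-narrow pair. Since $\delta\leq\delta/\lambda\leq 2$, there is an integer $n$ with $0\leq n\leq J+3$ and $8b^{-n-1}<\delta/\lambda\leq 8b^{-n}$. For this $n$, we have
\[
N_{\gamma_i}(y,z;\delta)\leq b\lambda^{-1}N_{\gamma_i'}(y,z';8b^{-n}).
\]
By Lemmas \ref{compare} and \ref{step}, the integral is therefore
\[
\ll\lambda^{1-2r}K_n(J^{-2})\leq\sigma^{-\eta}\big(1+O(1/J)\big)^{J+3}\ll\sigma^{-\eta}.
\]

In general, we cut each $\tau_i$ into $J^2$ equal parts, and write $\gamma_i=\sum_a\gamma_{i,a}$ accordingly. We apply the above to each pair of non-zero pieces, using homogeneity and the subadditivity of $r$th powers. The lemma follows, since H\"older's inequality gives
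\[
\sum_a\|\gamma_{i,a}\|^r\leq J^{2(1-r)}\|\gamma_i\|^r\leq J\|\gamma_i\|^r.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{main}}\label{PfMain}
Let $\gamma$ be a finite measure on $\R\times[1,2]$ which, for every $\sigma>0$, gives mass at most $\sigma$ to each axis-parallel square of side $\sigma$. Our first goal is the estimate
\begin{equation}\label{cordoba}
\iint N_\gamma^q\,dz\,d\mu(y)\ll J^3\|\gamma\|.
\end{equation}
For an interval $\tau$ or a square $S$, let $N_\tau$ and $N_S$ be formed from the restrictions of $\gamma$ to $\R\times\tau$ and to $S$ respectively.

Consider the dyadic partitions of $[1,2]$ into intervals of length $2^{-a}$, for $0\leq a\leq J$. Call two intervals of the same length neighbours if their closures meet. Write $\tau\sim\tau'$ if they are not neighbours but their parents are. The products $\tau\times\tau'$ with $\tau\sim\tau'$, together with the products of neighbours of length $2^{-J}$, partition $[1,2]^2$. We expand $N_\gamma^2$ along this partition and take $r$th powers, to find that
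\begin{equation}\label{whitney}
N_\gamma^q\ll\sum_{|\tau|=2^{-J}}N_\tau^q+\sum_{a\leq J}\sum_{\substack{\tau\sim\tau'\\ |\tau|=2^{-a}}}(N_\tau N_{\tau'})^r.
\end{equation}

When $|\tau|=2^{-J}$ and $y\in[0,1]$, the lines counted by $N_\tau$ at $(y,z)$ lie in a square of side $3\delta$. Thus $N_\tau\leq 3$, so $N_\tau^q\ll N_\tau$, and the first sum in (\ref{whitney}) has integral $O(\|\gamma\|)$.

For the second sum, fix $a$, put $\sigma=2^{-a}$, and partition each strip $\R\times\tau$ into squares of side $\sigma$. Then $(N_\tau N_{\tau'})^r\leq\sum_{S,S'}(N_SN_{S'})^r$, where $S$ and $S'$ run over the squares of the two strips. If $(x,t)\in S$ and $(x',t')\in S'$ are counted at the same point $(y,z)$ with $y\in[0,1]$, then
\[
|x-x'|\leq|t-t'|+2\delta\leq 8\sigma.
\]
Each square therefore occurs in only $O(1)$ pairs which contribute. Since $\gamma(S),\gamma(S')\leq\sigma$ and $2r=1+\eta$, Lemma \ref{bilinear} shows that such a pair contributes
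\[
\ll J^2\sigma^{-\eta}\big(\gamma(S)\gamma(S')\big)^r\leq J^2\big(\gamma(S)+\gamma(S')\big).
\]
The total for each $a$ is $O(J^2\|\gamma\|)$, and (\ref{cordoba}) follows.

We now pass to the maximal operator. Let $p_0=q/\eta=18b^6+1$, which is the exponent conjugate to $q$. Let $f\in L^{p_0}(\R)$ and $\lambda>0$. The averages defining $M_\delta f$ are continuous in $x$, so the set $\{M_\delta f>\lambda\}$ is open. Let $X$ be a compact subset of it. By compactness, there is a Borel function $t\colon X\to[1,2]$ taking finitely many values, such that the average at $x$ with dilation $t(x)$ exceeds $\lambda$.

Let $\gamma$ be the image of the measure $(1+|\theta|)^{-1}\mathbf{1}_X\,dx$ under the map
\[
x\mapsto\big(x+t(x)\theta,\,t(x)\big).
\]
The preimage of a square of side $\sigma$ lies in an interval of length $(1+|\theta|)\sigma$, so (\ref{cordoba}) applies. Integrating the averages over $X$ and using H\"older's inequality, we obtain
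\[
\lambda|X|\leq\frac{1+|\theta|}{2}\iint|f(z)|N_\gamma\,dz\,d\mu(y)\ll\|f\|_{p_0}\big(J^3|X|\big)^{1/q}.
\]
As $3p_0/q=3/\eta=A$, we conclude that
\begin{equation}\label{weak}
|\{M_\delta f>\lambda\}|\ll J^A\lambda^{-p_0}\|f\|_{p_0}^{p_0}.
\end{equation}

Finally, let $p>p_0$ and $f\in L^p(\R)$. Since $M_\delta$ does not increase the $L^\infty$ norm, we may apply (\ref{weak}) to the part of $f$ where $|f|>\lambda$, to get
\[
|\{M_\delta f>2\lambda\}|\ll J^A\lambda^{-p_0}\int_{|f|>\lambda}|f|^{p_0}.
\]
Multiplying by $\lambda^{p-1}$ and integrating over $\lambda>0$ gives $\|M_\delta f\|_p^p\ll J^A\|f\|_p^p$, which is Theorem \ref{main}. \qed

\section{Proof of Theorem \ref{sharp}}\label{PfSharp}
We return to the original digit set $D$, and first check that almost every $\theta$ is rich. It suffices that, for all large $k$, each word of length $k$ should occur among the first $b^{2k}$ digits of the fractional part of $\theta$. On splitting these digits into disjoint blocks, we see that this fails with probability at most $b^k\exp(-b^{-k}\lfloor b^{2k}/k\rfloor)$. This is summable in $k$, so the Borel--Cantelli lemma applies. In Champernowne's constant, every such word occurs among the first $O(kb^k)$ digits.

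Fix a rich $\theta$ and a large integer $k$, and put $L=2b^{2k}$. The idea is that a tiny change of dilation lets us use the digits of $\theta$ to cancel a block of digits of $x$. For $x\in\R$, choose $n=n(x)$ with $0\leq n\leq L/2$ such that $b^L(x+\theta)+b^n\theta$ lies within $b^{-k}$ of an integer. Set $s(x)=1+b^{n-L}$. Then $s$ takes finitely many values, all in $(1,1+b^{-L/2}]$, and for every $y$ we have
\begin{equation}\label{steer}
b^L\big(x+s(x)(y+\theta)\big)\equiv b^Ly+b^ny+\xi\pmod 1,\qquad|\xi|\leq b^{-k}.
\end{equation}
In the quantitative statements we may assume that $\delta$ is small. We then take $k$ to be the largest integer with $b^{-L-k}\geq\delta$, so that
\begin{equation}\label{size}
b^{2k}\asymp\log 1/\delta.
\end{equation}
Put $R=2|\theta|+3$, and note that $x+t(C+\theta)\subset[-R,R]$ whenever $x\in[0,1]$ and $t\in[1,2]$.

We begin with (ii). If $y\in C$, then $b^Ly$ and $b^ny$ lie in $C+\Z$. By (\ref{steer}), the $b^{-L-k}$-neighbourhood of each set $x+s(x)(C+\theta)$ lies in the closed set
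\[
P_k=\{z\in\R\mid \operatorname{dist}(b^Lz,C+C+\Z)\leq 2b^{-k}\}.
\]
The set $C+C$ is covered by $(\#(D+D))^k$ intervals of length $2b^{-k}$. Hence $P_k$, which has period $b^{-L}$, has density at most $6(\#(D+D)/b)^k$. Together with (\ref{size}), this gives $V(\delta)\ll(\log 1/\delta)^{-c}$.

To obtain a null set, we iterate. Start with the constant function $t_0=1$ on $[0,1]$, and with $\epsilon_0=1$. Given a function $t_i\colon[0,1]\to[1,2]$ with finite range $T_i$, and a number $\epsilon_i>0$, define
\[
t_{i+1}(x)=t_i(x)\,s\big(x/t_i(x)\big),\qquad E_{i+1}=[-R,R]\cap\bigcup_{v\in T_i}vP_k.
\]
Here we choose $k$ so large that $|E_{i+1}|<2^{-i}$ and
\[
0\leq t_{i+1}-t_i\leq\frac{\epsilon_i}{2(1+|\theta|)}.
\]
As $E_{i+1}$ is compact, we can choose $0<\epsilon_{i+1}\leq\epsilon_i/2$ so that its closed $\epsilon_{i+1}$-neighbourhood $E_{i+1}'$ also has measure less than $2^{-i}$. The increments sum to at most one, so every $t_i$ takes values in $[1,2]$. The limit $t=\lim t_i$ does too, and it satisfies $|t-t_i|\leq\epsilon_i/(1+|\theta|)$.

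For $i\geq 1$ we have $x+t_i(x)(C+\theta)\subset E_i$ by construction, and hence $x+t(x)(C+\theta)\subset E_i'$. Thus $\bigcap_{i\geq 1}E_i'$ is a compact Nikodym set of measure zero. The union of its integer translates is a null set containing a scaled copy of $C+\theta$ about every point of $\R$.

We turn to (i). Since $C$ is null, the image of $\mu$ in $\R/\Z$ is not Lebesgue measure. There is therefore an integer $m\neq 0$ for which $\omega=\int e(my)\,d\mu(y)$ is non-zero. Put $\alpha=|\omega|^2$ and $h=\lfloor k/2\rfloor$, and let
\[
T(z)=\frac 1h\sum_{i=0}^{h-1}e(mb^iz).
\]
We have $|T'|\ll b^{k/2}$. By (\ref{steer}), for $|w|\leq\delta$ we therefore have
\begin{equation}\label{Tapprox}
T\big(b^L(x+s(x)(y+\theta)+w)\big)=T(b^Ly+b^ny)+O(b^{-k/2}).
\end{equation}
Let $H=L-n\geq L/2$, and write $y=y_H+b^{-H}y'$, where $y'$ has law $\mu$ and is independent of $y_H$. Since $\mu$ is invariant under multiplication by $b$ modulo one, we find that
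\[
\int T(b^Ly+b^ny)\,d\mu(y)=\int e(mb^Hy+my)\,d\mu(y)=\omega^2+O(b^{-H}).
\]
For large $k$, the modulus of the left-hand side of (\ref{Tapprox}) thus has mean at least $3\alpha/4$ over $y$ and $w$. It never exceeds one, so it is at least $\alpha/4$ with probability at least $\alpha/2$. Consequently, the indicator function $f$ of the set
\[
\{z\in[-R-1,R+1]\mid|T(b^Lz)|\geq\alpha/4\}
\]
satisfies $M_\delta f\geq\alpha/2$ on $[0,1]$.

It remains to bound $\|f\|_p$. If $z$ is uniform on $\R/\Z$, then so is $u=mb^Lz$, and the conditional expectation of $e(b^iu)$ given $b^{i+1}u$ is zero. Read in reverse order, the terms of $T(b^Lz)$ are therefore martingale differences. Azuma's inequality \cite{Az} states that a sum of $h$ real martingale differences, each bounded by one, has modulus at least $a$ with probability at most $2\exp(-a^2/2h)$. Applying this to the real and imaginary parts, and recalling (\ref{size}), we obtain
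\[
\|f\|_p^p\ll\exp(-\alpha^2h/64)\ll(\log 1/\delta)^{-c}
\]
for a suitable $c=c(b,D)>0$. This proves (i), and with it Theorem \ref{sharp}. \qed

\end{document}
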